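\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corol}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\hat X}
\newcommand{\m}{\mathfrak m}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Qc}{\mathcal Q}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\im}{im}

\begin{document}
\begin{center}
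{\bfseries\Large A Fourier transform for ramified Lagrangian\\[8pt]
submanifolds in families of real tori}
\par\bigskip Claude. Autonomous unpublished manuscript
\end{center}

\begin{quote}\small{\sc Abstract.}
Let $X$ be a closed symplectic manifold fibred in smooth Lagrangian tori over a base with $\pi_2=0$. We construct a Fourier transform for graded Lagrangian branes $S\subset X$ bounding no holomorphic discs, whatever their position relative to the fibres. For all large multiples of the symplectic form, the transform is a perfect complex on the dual \emph{complex} manifold. Its asymptotic expansion is the instanton series of family Floer theory, and Ext groups of transforms reproduce Floer cohomology with its product. No convergence hypothesis is made. We prove that, up to a gauge transformation, any divergence is confined to $b_1(S)$ scalar series.
\end{quote}

\section{Introduction}
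According to Strominger, Yau and Zaslow \cite{SYZ}, mirror manifolds are dual torus fibrations, and one expects their branes to be exchanged by a Fourier transform along the fibres. Let $X\to B$ be a symplectic manifold fibred in smooth Lagrangian tori, and let $\X$ be the dual complex manifold. For Lagrangians transverse to the fibres the transform was built in \cite{AP,LYZ}. Bruzzo, Marelli and Pioli \cite{BMP} allowed Lagrangians that cut the fibres along parallel affine subtori (their conditions C2 and C3). They proved that $U(1)$ local systems on these correspond bijectively to a class of holomorphic line bundles with connection on complex submanifolds of $\X$. Two of the problems they left open are to transform Lagrangians that ramify over $B$, where quantum corrections are expected, and to compare Floer cohomology on $X$ with sheaf cohomology on $\X$.

Over the complex numbers, the answers known to us concern special cases. Fukaya treated affine Lagrangians in tori \cite{Fu1}, Chan and Suen studied unramified immersed multisections \cite{CS}, and Marelli constructed local corrections near caustics when $\dim B=2$ \cite{Ma}. Fukaya also outlined a general construction \cite{Fu2}, which assumes that the series counting holomorphic strips converge. The strongest general result is Abouzaid's \cite{Ab1,Ab2,Ab3}. Following Kontsevich and Soibelman \cite{KS}, he avoids the convergence problem by replacing $\X$ with a rigid analytic space $Y$ over the Novikov field, and he embeds the Fukaya category in the twisted derived category of $Y$. His objects are given by formal series, and do not as they stand define sheaves on $\X$.

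In this paper we solve both problems on $\X$ itself, for all sufficiently large multiples of the symplectic form (Theorem \ref{main}). The conditions C2 and C3 are dropped, as is the existence of a Lagrangian section. What remains are Abouzaid's hypotheses: $X$ is closed, $\pi_2(B)=0$, and the Lagrangian $S$ is graded, relatively Pin, and bounds no holomorphic discs. The transform of $S$ is a complex of holomorphic sheaves which has the full instanton series as its asymptotic expansion. Its fibres and Ext groups are given by Floer cohomology, and it determines $S$ as an object of the Fukaya category. It belongs to a convergent family of cochains with $b_1(S)$ parameters, and only the values of these parameters have to be resummed. If $b_1(S)=0$, the corrections converge in a suitable gauge.

All the Floer theory we use is quoted from Abouzaid. The new ingredient is Theorem \ref{transfer}, which carries perfect complexes from $Y$ to $\X$ without changing their Ext groups. For projective $Y$ one could try to specialize algebraically, but in general $\X$ is not even K\"ahler, and our argument is analytic. It draws on several classical ideas. For finitely many analytic equations, formal solutions lie in convergent families by Artin and P\l oski \cite{Ar,Pl}, and are expansions of true solutions by Tougeron \cite{To}. Multiplicative sections of the Taylor map in one variable appear in \cite{vdP}. We also use the gauge fixing of Kuranishi \cite{Ku}, the compactness argument of Cartan and Serre, and the twisting cochains of O'Brian, Toledo and Tong \cite{OTT}.

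Section \ref{absolute} deals with the absolute case, in which there is no base and one only has to sum series, operators and solutions of the Maurer--Cartan equation. In section \ref{relative} we apply this over $B$, prove the main theorem, and compare it with the transform of \cite{BMP}. Section \ref{conclusions} discusses the scope of the results. Two longer proofs are given in the Appendices.

\section{The absolute case}\label{absolute}

\subsection{Operators over the Novikov field}
Let $K$ be the field of series $\sum c_jT^{\lambda_j}$ with $c_j\in\C$, $\lambda_j\in\R$ and $\lambda_j\to+\infty$. It is algebraically closed, and complete for the valuation $v$ given by the least exponent. We set $\m=\{v>0\}$. Limits of objects over $K$ always refer to $v$.

For a countable set $\Gamma$, the \emph{space} $K\langle\Gamma\rangle$ consists of the sums $u=\sum c_{\lambda\gamma}T^\lambda e_\gamma$ with complex coefficients which have, for each $N$, finitely many terms with $\lambda\le N$. The sum of those terms is denoted by $u_{\le N}$. A \emph{family of operators} $F\colon K\langle\Gamma\rangle\to K\langle\Gamma'\rangle$ in the variables $s=(s_1,\dots,s_n)$ is given by columns
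$$Fe_\gamma=\sum_{\lambda,\alpha,\gamma'}c^\gamma_{\lambda\alpha\gamma'}\,T^\lambda s^\alpha e_{\gamma'}.$$
Each column obeys the same finiteness condition, and the infimum $v(F)$ of all the exponents $\lambda$ must not be $-\infty$. For $n=0$ these are the continuous $K$-linear maps, which we call \emph{operators}. Scalars and vectors are operators with source $K$, and bilinear maps are operators with source $K\langle\Gamma_1\times\Gamma_2\rangle$. A family can be evaluated at any point of $\m^n$.

For $0<t<1$ put
$$\|F\|_t=\sup_\gamma\sum_{\lambda,\alpha,\gamma'}|c^\gamma_{\lambda\alpha\gamma'}|\,t^\lambda .$$
This is submultiplicative for compositions and tensor products. If $F_j\to F$ and $\|F_j\|_t\le1$ for all $j$, then $\|F\|_t\le1$, since every coefficient is eventually constant. We call $F$ \emph{convergent} if $\|F\|_{t_1}<\infty$ for some $t_1$. In that case
\begin{equation}\label{decay}
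\|F\|_t\le (t/t_1)^{v(F)}\|F\|_{t_1}\qquad(t\le t_1).
\end{equation}
Setting $T=t$ then gives bounded operators $F_t(s)\colon\ell^1(\Gamma)\to\ell^1(\Gamma')$ of norm at most $\|F\|_t$, for $s$ in the unit polydisc of $\C^n$. They depend holomorphically on $(\log t,s)$.

Convergent scalar families $G_1,\dots,G_n$ of positive valuation can be substituted for the variables of a convergent $F$. Indeed $\|G_j\|_t\le1$ for small $t$ by (\ref{decay}), so that $\|F\circ G\|_t\le\|F\|_t$ and $(F\circ G)_t=F_t\circ G_t$.

\subsection{Summation}
For $\xi\in K^n$ and an integer $N\ge0$, define $\xi^{[N]}\in\m^n$ by $\xi=\xi_{\le N}+T^N\xi^{[N]}$. If $M>0$, then $\xi^{[N]}=c+T^M\xi^{[N+M]}$, where $c$ is a finite sum with $v(c)>0$. The \emph{recentred} family $F'(s)=F(c+T^Ms)$ is convergent if $F$ is, and
\begin{equation}\label{recentre}
F'(\xi^{[N+M]})=F(\xi^{[N]}),\qquad v\bigl(F'-F(\xi^{[N]})\bigr)\ge v(F)+M .
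\end{equation}

Call a finite set $\eta=\{\eta_1,\dots,\eta_n\}\subset K$ \emph{free} if $F(\eta^{[N]})\ne0$ for every $N$ and every nonzero convergent scalar family $F$ in $n$ variables. By Zorn's lemma there is a maximal set $\Xi\subset K$ all of whose finite subsets are free. We fix one.

\begin{lemma}\label{implicit}
Every element of $K$ has the form $F(\eta^{[N]})$, with $\eta\subset\Xi$ finite and $F$ a convergent scalar family.
\end{lemma}
\begin{proof} See Appendix A. \end{proof}

\begin{defin}
An operator is \emph{summable} if it has the form $F(\eta^{[N]})$, with $\eta\subset\Xi$ finite and $F$ a convergent family. It is \emph{approximable} if it is a limit of convergent operators.
\end{defin}

Convergent operators are summable, and summable ones are approximable by (\ref{recentre}). We call these the three \emph{classes}. By adding variables and recentring, finitely many summable operators can be presented with the same $\eta$ and $N$. Hence each class is closed under sums, compositions and tensor products. Every vector is approximable, and every scalar is summable.

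If $A$ lies in one of the classes and $v(A)>0$, so does $(1-A)^{-1}=\sum A^j$. For convergent operators and families this follows from (\ref{decay}). In the summable case one first recentres so that $v(F)>0$, and the approximable class is closed under limits. In particular, the scalars of each class form a field.

Given a vector $u$ and vectors $\tilde u_t\in\ell^1(\Gamma)$, we write $\tilde u_t\sim u$ if $\|\tilde u_t-(u_{\le N})_t\|=O(t^N)$ for every $N$ as $t\to0$. Write $u=\sum u_jT^{\lambda_j}$ with finitely supported complex vectors $u_j$, and choose $\epsilon_j>0$ with $\sum\epsilon_j\|u_j\|<\infty$. The \emph{Borel--Ritt sum}
\begin{equation}\label{ritt}
\tilde u_t=\sum_j u_j\,t^{\lambda_j}\,(1-e^{-\epsilon_j/t})
\end{equation}
is real analytic in $t\in(0,1)$ and satisfies $\tilde u_t\sim u$, because $|1-e^{-\epsilon/t}|\le\epsilon/|t|$ when $\operatorname{Re}t>0$. Such sums do not respect products. The next result corrects this for summable operators.

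\begin{prop}\label{sum}
To each summable operator $A$ one can assign a germ at $t=0^+$ of a real analytic family of bounded operators $A_t\colon\ell^1(\Gamma)\to\ell^1(\Gamma')$, so that:
\begin{enumerate}
\item sums, compositions and tensor products are preserved, and for convergent $A$ one obtains $A_t$ by setting $T=t$;
\item $\|A_t\|=O(t^{v(A)})$ for $A\ne0$; in particular $u_t\sim u$ for every summable vector $u$;
\item for every convergent family $F$ and every $\xi\in\m^n$, the operator $F(\xi)$ is summable and $F(\xi)_t=F_t(\xi_t)$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix a Borel--Ritt sum $\eta_t$ of each $\eta\in\Xi$. The functions $\eta^{[N]}_t=t^{-N}(\eta_t-(\eta_{\le N})_t)$ tend to $0$ with $t$. For $A=F(\eta^{[N]})$ set $A_t=F_t(\eta^{[N]}_t)$. This germ does not change when we add variables or recentre. Two presentations of $A$ with the same $\eta$ and $N$ coincide, by freeness applied to each matrix entry of their difference. So $A_t$ is well defined, and 1 follows.

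By (\ref{recentre}) we may assume $v(F)\ge v(A)$, and then 2 follows from (\ref{decay}). For 3, Lemma \ref{implicit} gives $\xi=G(\eta^{[N]})$, and after recentring $v(G)>0$. Thus $F(\xi)=(F\circ G)(\eta^{[N]})$ with $F\circ G$ convergent.
\end{proof}

We fix this \emph{summation} from now on. Since $K$ is a field, $c\ne0$ implies $c_t\ne0$ for all small $t$.

\subsection{Complexes with finite-dimensional cohomology}
In this section a complex is a bounded graded space $C$ whose differential $d$ is an operator. A \emph{retraction} of $C$ consists of a finite-dimensional graded space $V$ with zero differential, chain maps $\iota\colon V\to C$ and $\varpi\colon C\to V$, and an operator $h$ of degree $-1$, such that
$$\varpi\iota=1,\qquad 1-\iota\varpi=dh+hd .$$
It identifies $V$ with $H^\bullet(C)$.

\begin{lemma}\label{fredholm}
Let $d$ lie in one of the three classes. Suppose that there are convergent operators $h_0$ of degree $-1$ and $\kappa_0$ of degree $0$, with $\kappa_0$ of finite rank, such that $v(1-dh_0-h_0d-\kappa_0)>0$. Then $C$ has a retraction in that class. The hypothesis holds whenever $C$ has an approximable retraction.
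\end{lemma}
\begin{proof}
The operator $R=dh_0+h_0d+\kappa_0$ has an inverse $G$ in the class, and $Gd-dG=G(d\kappa_0-\kappa_0d)G$ has finite rank. With $h_1=h_0G$, the operator
$$\kappa=1-dh_1-h_1d=\kappa_0G-h_0(Gd-dG)$$
is therefore a chain map of finite rank, homotopic to $1$.

Its image $W$ is a subcomplex, with a basis made of columns of $\kappa$. In this basis the inclusion $\iota_1\colon W\to C$ lies in the class. Inverting a maximal nonsingular submatrix of $\iota_1$ gives a left inverse $r$ in the class. Then $\varpi_1=r\kappa$ is a chain map with $\iota_1\varpi_1=\kappa\simeq1$.

The differential $rd\iota_1$ of $W$ is a finite matrix over the field of scalars of the class. So we may replace $W$ by its cohomology, keeping $\iota_1\varpi_1\simeq1$. Now $e=\varpi_1\iota_1$ is homotopic, hence equal, to $e^2$. Take $V=\im e$, $\iota=\iota_1|_V$ and $\varpi=e\varpi_1$. Then $\varpi\iota=1$ and $\iota\varpi=(\iota_1\varpi_1)^2\simeq1$, and all the homotopies lie in the class.

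The last claim follows by approximating the three operators of the given retraction.
\end{proof}

\subsection{The Maurer--Cartan equation}
Let $\A$ be a bounded graded space which is a differential graded algebra, with convergent unit, product and differential $\delta$. Let $a\in\A^1$ satisfy $\delta a+a^2=0$, and put $d=\delta+[a,\cdot\,]$. An invertible $\theta\in\A^0$ takes $a$ to another solution
$$\theta\cdot a=\theta a\theta^{-1}-(\delta\theta)\theta^{-1}=a-(d\theta)\theta^{-1}.$$
We assume nothing about the growth of the coefficients of $a$.

\begin{prop}\label{kuranishi}
Suppose that $(\A,d)$ has an approximable retraction, and let $n=\dim H^1(\A,d)$. There are $\theta\in\A^0$, with $v(\theta-1)$ as large as we wish, a convergent family $U$ of elements of $\A^1$ in $n$ variables, and $\xi\in\m^n$, such that $\theta\cdot a=U(\xi)$.
\end{prop}
\begin{proof}
Let $(\iota,\varpi,h)$ be the retraction and let $N$ be large. We write $v\gtrsim N$ when $v\ge N-c$ for a constant $c$ independent of $N$. Choose convergent $a_0,\iota_0,\varpi_0,h_0$ differing from $a,\iota,\varpi,h$ by terms of valuation at least $N$. Set $d_0=\delta+[a_0,\cdot\,]$ and $\mu=\delta a_0+a_0^2$. Both are convergent, and $v(\mu)\gtrsim N$.

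On $\A^1$ the operator $e=dh$ is idempotent, since $dhd=d$. Put $e'=d_0h_0$ and $\epsilon=e'^2-e'$, so that $v(\epsilon)\gtrsim N$. The binomial series gives a convergent idempotent
$$e_0=\tfrac12+(e'-\tfrac12)(1+4\epsilon)^{-1/2},\qquad v(e_0-e)\gtrsim N.$$

We first fix the gauge. For $w$ in the complete set $\{w\in\im e_0: v(w)\ge N/2\}$ let $\theta=1+hw$, so that $d\theta=ew$. The map
$$w\longmapsto w+e_0(\theta\cdot a-a_0)=e_0\bigl[(a-a_0)+(e_0-e)w+(ew)(1-\theta^{-1})\bigr]$$
has values of valuation $\gtrsim N$, and is a contraction of that set for large $N$. At its fixed point, $u=\theta\cdot a-a_0$ satisfies
$$e_0u=0,\qquad v(u)\gtrsim N,\qquad d_0u=-\mu-u^2 .$$

The convergent operator $R=e_0+h_0d_0+\iota_0\varpi_0$ on $\A^1$ has $v(R-1)\gtrsim N$, so its inverse is convergent. The equations for $u$ give $Ru=\iota_0\varpi_0u-h_0(\mu+u^2)$. Put $y=T^{-N/2}u$ and $\xi=T^{-3N/4}\varpi_0u\in\m^n$. Then $y=F(\xi)+Q(y,y)$, where
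$$F(s)=R^{-1}\bigl(T^{N/4}\iota_0s-T^{-N/2}h_0\mu\bigr),\qquad Q(y,y')=-T^{N/2}R^{-1}h_0(yy').$$
Both $F$ and $Q$ are convergent, and have positive valuation for large $N$.

The families $G_0=0$, $G_{j+1}=F+Q(G_j,G_j)$ thus have a limit $G$. Choose $t$ with $\|F\|_t,\|Q\|_t\le\frac12$. By induction $\|G_j\|_t\le1$, so $G$ is convergent. Finally $y=G(\xi)$, because both are fixed by the contraction $y'\mapsto F(\xi)+Q(y',y')$ of $\{v\ge0\}$. Take $U=a_0+T^{N/2}G$.
\end{proof}

\section{Relative theory}\label{relative}

\subsection{The geometric setting}
Let $f\colon X\to B$ be a fibration of a closed symplectic manifold $(X,\omega)$ in smooth $g$-dimensional Lagrangian tori, and let $\hat f\colon\X=R^1f_*\R/R^1f_*\Z\to B$ be the dual family. We use action coordinates $x$ on $B$ and the associated fibre coordinates $w$ on $\X$. Let $\Aff$ be the locally constant sheaf of functions $\phi=\lambda+\langle m,x\rangle$ with $\lambda\in\R$ and $m\in\Z^g$. For $0<t<1$ we denote by $\X_t$ the manifold $\X$ with the complex structure for which the functions
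$$z_t^\phi=t^{\phi(x)}e^{-2\pi i\langle d\phi,w\rangle}$$
are holomorphic. This is the complex manifold that \cite{BMP} attaches to the form $\frac{|\log t|}{2\pi}\,\omega$.

A \emph{polytope} is a compact convex subset $P$ of an affine chart, cut out by finitely many inequalities $\phi\ge0$ with $\phi\in\Aff$. Let $\Oc(P)$ be the algebra of series $\sum c_\phi z^\phi$, where $\phi$ runs over the sections of $\Aff$ near $P$, having for each $N$ finitely many terms with $\min_P\phi\le N$. We set $z^\lambda=T^\lambda$ for constant $\lambda$, and $\Oc(\emptyset)=0$. These are affinoid algebras, and they glue to the rigid analytic space $Y\to B$ of \cite{KS,Ab1}.

We regard $\Oc(P)$ as the space $K\langle\Gamma_P\rangle$, with $\Gamma_P=\{\phi:\min_P\phi=0\}\simeq\Z^g$. Products and restrictions send basis vectors to basis vectors times $T^\lambda$ with $\lambda\ge0$, so they are convergent operators. For the restriction to a polytope $Q\subset\Int P$ one has $\lambda\ge c\,|d\phi|$ with $c>0$. \emph{Such a restriction is therefore a limit of convergent operators of finite rank.} Setting $T=t$ turns $\ell^1(\Gamma_P)$ into the Banach algebra $\Oc_t(P)$ of normally convergent Laurent series on $\hat f^{-1}(P)\subset\X_t$.

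A \emph{cover} $\Pc=(P_i)$ is a finite ordered family of polytopes whose interiors cover $B$, so small that the members meeting any given one lie in a common chart. The intersections $P_I$, for $I=(i_0<\dots<i_p)$, are then polytopes. The open sets $\hat f^{-1}(\Int P_I)\subset\X_t$ are Stein, being logarithmically convex Reinhardt domains in $(\C^*)^g$. A \emph{shrinking} of $\Pc$ is a cover $\Qc$ with $Q_i\subset\Int P_i$. Every cover has one.

We also fix a normalized \v Cech cocycle
\begin{equation}\label{gerbe}
\beta_{ijk}=c_{ijk}\,z^{\phi_{ijk}},\qquad c_{ijk}\in\C^*,\quad\phi_{ijk}\in\Aff.
\end{equation}
It defines gerbes $\beta$ on $Y$ and $\beta_t$ on $\X_t$. Sheaves are understood to be twisted by these gerbes.

\subsection{Complexes associated with a cover}
Let $E=(E_i)$ and $E'=(E'_i)$ be collections of finite-dimensional graded complex vector spaces. Put
$$C_\Pc(E,E')=\bigoplus_{I=(i_0<\dots<i_p)}\Oc(P_I)\otimes\Hom(E_{i_p},E'_{i_0}),$$
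graded by $p$ plus the internal degree. As in \cite{OTT}, define
$$(\delta u)_I=\sum_{0<l<p}(-1)^lu_{I\setminus i_l},\qquad
(uu')_I=\sum_{l=0}^p(-1)^{q_l(p-l)}\beta_{i_0i_li_p}\,u_{i_0\dots i_l}\,u'_{i_l\dots i_p},$$
where $q_l$ is the internal degree of $u_{i_0\dots i_l}$. These operations are convergent, and make $C_\Pc(E,E)$ a differential graded algebra.

A \emph{twisting cochain} is an element $a\in C^1_\Pc(E,E)$ with $\delta a+a^2=0$ such that each $a_{ij}$ is a homotopy equivalence from $(\Oc(P_{ij})\otimes E_j,a_j)$ to $(\Oc(P_{ij})\otimes E_i,a_i)$. Given two of them, we write $C_\Pc(a,a')$ for $C_\Pc(E,E')$ with the differential $du=\delta u+a'u-(-1)^{|u|}ua$. The same definitions apply with coefficients in $\Oc_t(P_I)$, or in the holomorphic functions on $\hat f^{-1}(\Int P_I)$. We then write $C_{\Pc,t}$ and $C^{\rm hol}_{\Pc,t}$.

We use the following standard facts \cite{OTT,We}, on both $Y$ and $\X_t$. The argument is recalled, with our conventions, at the end of Appendix B.
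\begin{itemize}
\item[(T1)] A twisting cochain defines a perfect complex, quasi-isomorphic to $(\Oc\otimes E_i,a_i)$ over the $i$th set of the cover. The complexes $C_\Pc$ on $Y$ and $C^{\rm hol}_{\Pc,t}$ on $\X_t$ compute the Ext groups, compatibly with products and shrinkings.
\item[(T2)] A complex on $Y$ which over each $P_i$ is quasi-isomorphic to a bounded complex of finite free modules is defined by a twisting cochain with those local complexes.
\end{itemize}

\begin{prop}\label{shrink}
Let $a,a'$ be twisting cochains on $\Pc$, and let $\Qc$ be a shrinking. The restriction $\rho\colon C_\Pc(a,a')\to C_\Qc(a,a')$ is a homotopy equivalence, with approximable inverse and homotopies. For twisting cochains with coefficients in $\Oc_t$, the restriction $C_{\Pc,t}\to C_{\Qc,t}$ is also a homotopy equivalence.
\end{prop}
\begin{proof} See Appendix B. \end{proof}

\begin{corol}\label{retr}
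The complex $C_\Qc(a,a')$ has an approximable retraction.
\end{corol}
\begin{proof}
We have $1-\rho\sigma=dh+hd$ with $\sigma$, $h$ and $d$ approximable. Since $\rho$ is a limit of convergent operators of finite rank, Lemma \ref{fredholm} applies.
\end{proof}

\subsection{From the rigid mirror to the complex mirror}
We begin with a local remark.

\begin{lemma}\label{open}
Consider a bounded complex of finite free $\Oc(P)$-modules whose differential $D$ has summable entries. Suppose that $Dh+hD=1$ in a set $Z$ of degrees, for some $\Oc(P)$-linear $h$. Then, for all small $t$, the fibre of $D_t$ at every point of $\hat f^{-1}(P)$ is exact in those degrees. If $Z=\Z$, the summed complex is contractible over $\Oc_t(P)$.
\end{lemma}
\begin{proof}
Let $h'=h_{\le N}$ with $N$ large. In the given degrees $1-Dh'-h'D$ is summable and has positive valuation, so the norm of its sum tends to $0$. Hence the null-homotopic chain map $D_th'_t+h'_tD_t$ is invertible over $\Oc_t(P)$ in those degrees.
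\end{proof}

Fix a cover $\Pc$ and a shrinking $\Qc$. Below, $\E$ and $\E'$ are complexes on $Y$ defined by twisting cochains $a$ and $a'$ on $\Pc$. Each assertion about finitely many objects and classes holds for all $t$ below a positive bound depending on them.

\begin{thm}\label{transfer}
One can associate with each $\E$ perfect complexes $\E_t$ on $\X_t$, and with each class $u\in\Ext^k_Y(\E,\E')$ classes $u_t\in\Ext^k_{\X_t}(\E_t,\E'_t)$, so that:
\begin{enumerate}
\item $\E_t$ is defined by a twisting cochain $\tilde a_t$ on $\Qc$, real analytic in $t$, with $\tilde a_t\sim a$.
\item The map $u\mapsto u_t$ preserves sums, products and identities, and $(cu)_t=c_tu_t$ for $c\in K$. It takes a $K$-basis of $\Ext^k_Y(\E,\E')$ to a $\C$-basis of $\Ext^k_{\X_t}(\E_t,\E'_t)$.
\item Let $n=\dim\Ext^1_Y(\E,\E)$. On $\Qc$, the cochain $a$ is gauge equivalent to $U(\xi)$, where $U$ is a convergent family in $n$ variables and $\xi\in\m^n$. The complex $\E_t$ is also defined by $U_t(\xi_t)$.
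\end{enumerate}
\end{thm}
\begin{proof}
\emph{Objects.} By Corollary \ref{retr}, Proposition \ref{kuranishi} applies to the algebra $C_\Qc(E,E)$. It gives a summable solution $\bar a=\theta\cdot a=U(\xi)$. The element $\theta$ is closed and invertible in $C_\Qc(a,\bar a)$. Hence $\bar a_{ij}$ is homotopic to $\theta_ia_{ij}\theta_j^{-1}$, and $\bar a$ is a twisting cochain.

By Proposition \ref{sum}, $\bar a_t=U_t(\xi_t)$ solves the Maurer--Cartan equation exactly. It is a twisting cochain by Lemma \ref{open}, applied to the cones of the $\bar a_{ij}$. Let $\E_t$ be the complex it defines. This proves 3.

\emph{Asymptotics.} Let $\tilde\theta_t$ be a Borel--Ritt sum (\ref{ritt}) of $\theta$. By (\ref{decay}), convergent linear and bilinear maps preserve the relation $\sim$. We may take $v(\theta-1)$ large, and then the geometric series shows that $\tilde\theta_t$ is invertible for small $t$, with $\tilde\theta_t^{-1}\sim\theta^{-1}$. Since $\bar a_t\sim\bar a$, the cochain $\tilde a_t=\tilde\theta_t^{-1}\cdot\bar a_t$ satisfies $\tilde a_t\sim a$. It is gauge equivalent to $\bar a_t$, which proves 1.

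\emph{Morphisms.} The map $u\mapsto\theta'u\theta^{-1}$ is an isomorphism $C_\Qc(a,a')\to C_\Qc(\bar a,\bar a')$, approximable together with its inverse. So the second complex has an approximable retraction. Its differential is summable, and Lemma \ref{fredholm} provides a \emph{summable} retraction $(\iota,\varpi,h)$.

Every class now has a summable representative, in the image of $\iota$. An exact summable cocycle $u$ is the differential of the summable cochain $hu$. Summation is therefore well defined on cohomology, and it respects the algebraic operations. Summing the identities $\varpi\iota=1$, $d\iota=0$, $\varpi d=0$ and $1-\iota\varpi=dh+hd$ shows that the columns of $\iota_t$ form a basis of $H^\bullet(C_{\Qc,t}(\bar a_t,\bar a'_t))$. Any other $K$-basis differs from the columns of $\iota$ by an invertible matrix, whose sum is invertible.

It remains to identify this cohomology with Ext. Let $\Qc'$ be a shrinking of $\Qc$. By the Cauchy estimates there are restriction maps
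$$C_{\Qc,t}\longrightarrow C^{\rm hol}_{\Qc,t}\longrightarrow C_{\Qc',t}\longrightarrow C^{\rm hol}_{\Qc',t}.$$
The composite of the first two is a quasi-isomorphism by Proposition \ref{shrink}, and that of the last two by (T1). Thus the middle map is bijective on cohomology, and so is the first. This proves 2.
\end{proof}

Applying 2 to the identity class shows that any two choices of $\theta$ making $\theta\cdot a$ summable give canonically isomorphic complexes $\E_t$. In particular, if $a$ is gauge equivalent to a convergent cochain, then $\E_t$ is obtained by setting $T=t$ in the latter, whatever the summation.

A point $y=(b,w)\in\X$ also gives a point of $Y$, by
\begin{equation}\label{point}
z^\phi\longmapsto T^{\phi(b)}e^{-2\pi i\langle d\phi,w\rangle}.
\end{equation}
By a fibre of a complex we always mean the derived fibre.

\begin{prop}\label{fibres}
1. For each $y\in\X$ and all small $t$, the cohomology groups of the fibres of $\E$ and $\E_t$ at $y$ have the same dimensions.

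2. Let $\Omega\subset B$ be open and $\Omega'\subset\Omega$ compact. Suppose that the fibres of $\E$ at all points of $Y$ over $\Omega$ have cohomology only in a given, possibly empty, interval of degrees. Then for all small $t$ the same holds for all fibres of $\E_t$ over $\Omega'$.
\end{prop}
\begin{proof}
1. If $b\in\Int Q_i$, then (\ref{point}) is a convergent operator $\Oc(Q_i)\to K$, whose sum is evaluation at $y\in\X_t$. So the differential of the fibre of $\E_t$ is the sum of a finite matrix over $K$. Summation preserves the vanishing and the nonvanishing of its minors.

2. Cover $\Omega'$ by finitely many polytopes $P$, each contained in some $\Omega\cap\Int Q_i$. The hypothesis holds at every maximal ideal of the noetherian ring $\Oc(P)$. Hence $(\Oc(P)\otimes E_i,\bar a_i)$ is homotopy equivalent to a complex of projective modules placed in the given interval. Lemma \ref{open} applies to the remaining degrees.
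\end{proof}

\subsection{Invertibility}
The cochain $a$ is recovered from $\tilde a_t$ as its asymptotic expansion. The following statement does not refer to cochains.

\begin{prop}\label{inject}
If $\E\simeq\E'$, then $\E_t\simeq\E'_t$ for all small $t$. If $\E\not\simeq\E'$, then $\E_t\not\simeq\E'_t$ for all small $t$.
\end{prop}
\begin{proof}
The first claim follows from Theorem \ref{transfer}.2. For the second, choose bases of the four spaces of morphisms of degree zero between $\E$ and $\E'$. The conditions $u'u=1$ and $uu'=1$ become polynomial equations $p_l=0$ over $K$ in the coordinates of $u$ and $u'$. They have no solution, so the Nullstellensatz gives an identity $\sum q_lp_l=1$. Summing its finitely many coefficients, we see that the equations $(p_l)_t=0$ have no complex solution for small $t$. By Theorem \ref{transfer}.2, these are the equations for an isomorphism $\E_t\simeq\E'_t$ and its inverse.
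\end{proof}

\subsection{The ramified case}
Assume now that $\pi_2(B)=0$. Following \cite{Ab1,Ab3}, a \emph{brane} is a closed embedded Lagrangian $S\subset X$ equipped with:
\begin{itemize}
\item[(B1)] a tame almost complex structure for which $S$ bounds no nonconstant holomorphic disc;
\item[(B2)] a grading with respect to the fibration;
\item[(B3)] a Pin structure relative to the background class $f^*w_2(B)$.
\end{itemize}
Nothing is required of the map $S\to B$. The points of $Y$ are the pairs $(b,\alpha)$, where $\alpha$ is a rank-one local system on the fibre $X_b$ with holonomy in $\{v=0\}\subset K$. We quote the following theorem, dualizing where necessary to make the functor covariant.

\begin{thm}[Abouzaid]\label{abouzaid}
The fibration determines a gerbe of the form (\ref{gerbe}), in which $c_{ijk}=\pm1$ and $[\phi_{ijk}]$ is the obstruction to a Lagrangian section. For any finite set of branes there are perfect complexes $\Lc_S$ on $Y$ and isomorphisms
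$$HF^\bullet(S,S')\simeq\Ext^\bullet_Y(\Lc_S,\Lc_{S'})$$
compatible with products. Over a small polytope, $\Lc_S$ is a bounded complex of finite free modules, namely the Floer complex of a fibre with $S$. The fibre of $\Lc_S$ at $(b,\alpha)$ computes $HF^\bullet((X_b,\alpha),S)$.
\end{thm}

The construction is in \cite{Ab1,Ab2}, and full faithfulness is \cite[Theorem 1.1 and Corollary 1.2]{Ab3}. By (T2), on a fine enough cover each $\Lc_S$ is defined by a twisting cochain $a_S$ whose local differentials are the Floer differentials. We call $a_S$ the \emph{instanton series} of $S$.

\begin{defin}
The Fourier transform of the brane $S$ is the complex $\F_t(S)=(\Lc_S)_t$ on $\X_t$.
\end{defin}

\begin{thm}\label{main}
Let $X$ be a closed symplectic manifold fibred in smooth Lagrangian tori over a base $B$ with $\pi_2(B)=0$. For any finite set of branes there is $t_0>0$ such that, for $0<t<t_0$, the transforms $\F_t(S)$ are perfect complexes of $\beta_t$-twisted sheaves on the complex manifold $\X_t$ with the following properties.
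\begin{enumerate}
\item $\F_t(S)$ is defined by a holomorphic twisting cochain, real analytic in $t$, which is asymptotic to all orders to the instanton series $a_S$.
\item For all $k$,
$$\dim_\C\Ext^k_{\X_t}(\F_t(S),\F_t(S'))=\dim_K HF^k(S,S').$$
In corresponding bases, the structure constants of the Yoneda product are the sums $c_t$ of the structure constants $c$ of the Floer product.
\item $\F_t(S)\simeq\F_t(S')$ if and only if $S\simeq S'$ in the Fukaya category.
\item Given $(b,w)\in\X$, for all sufficiently small $t$ the cohomology of the fibre of $\F_t(S)$ at $(b,w)$ has the graded dimension of $HF^\bullet((X_b,w),S)$. Given a neighbourhood of $f(S)$, the support of $\F_t(S)$ lies over it for all sufficiently small $t$.
\item If $HF^\bullet((X_b,\alpha),S)$ is concentrated in degree $0$ for every $(b,\alpha)\in Y$, then $\F_t(S)$ is a twisted holomorphic vector bundle.
\item After shrinking the cover, $a_S$ is gauge equivalent to $U(\xi)$, where $U$ is a convergent family in $b_1(S)$ variables, and $\F_t(S)$ is defined by $U_t(\xi_t)$. If $b_1(S)=0$, the instanton series converges in this gauge, and $\F_t(S)$ does not depend on the summation.
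\end{enumerate}
\end{thm}
\begin{proof}
Claims 1 and 2 follow from Theorems \ref{abouzaid} and \ref{transfer}, and claim 3 from Proposition \ref{inject}. Claims 4 and 5 follow from Proposition \ref{fibres}; for the support, note that the Floer cohomology with $X_b$ vanishes when $b\notin f(S)$. By (B1) we have $HF^1(S,S)\simeq H^1(S,K)$, so claim 6 is Theorem \ref{transfer}.3. Apart from claim 4, only finitely many bounds on $t$ are involved.
\end{proof}

\begin{example}
Let $g=2$. Then $B$ is a torus or a Klein bottle, so $\pi_2(B)=0$ and $w_2(B)=0$. A graded Lagrangian surface satisfies (B1) for a generic almost complex structure \cite[\S8]{Se}. Thus Theorem \ref{main} applies to \emph{every} closed oriented embedded graded Lagrangian surface. Those of genus at least $2$ lie outside the scope of \cite{BMP,CS}, whose closed surfaces have Euler characteristic zero.

For instance, take $X=(\C/\Z[i])^2$ with $\omega=\operatorname{Re}(d\zeta_1\wedge d\zeta_2)$ and $f=\zeta_1$, so that the gerbe is trivial. Let $S$ be a smooth connected complex curve of genus at least $2$. It is a ramified covering of $B$, of some degree $r$. The curve and the fibres are special Lagrangian with the same phase, so all their transverse intersection points have the same degree, which we normalize to $0$. A fibre through a ramification point can be made transverse to $S$ by a small Hamiltonian isotopy which is a translation near the intersection points. Hence the Floer cohomology with every fibre has dimension $r$ and lies in degree $0$. By Theorem \ref{main}, $\F_t(S)$ is a holomorphic vector bundle of rank $r$ on the whole of $\X_t$, including the part over the caustic, and its Ext algebra is $H^\bullet(S,\C)$.
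\end{example}

\begin{example}
Suppose that $f$ has a Lagrangian section, and take $\beta=1$. Let $S$ be a Lagrangian section, locally the graph of $dh_j$, carrying a $U(1)$ local system with constant transition functions $c_{jk}$. In \cite{BMP} its transform has the connection form $-2\pi i\,\langle dh_j,dw\rangle$. The frames $t^{h_j}$ are holomorphic on $\X_t$, with transition functions $c_{jk}z_t^{h_k-h_j}$. So the transform of \cite{BMP} is the complex $\E_t$ attached by Theorem \ref{transfer} to the convergent cochain $a_{jk}=c_{jk}z^{h_k-h_j}$. Up to sign conventions, this cochain defines the line bundle on $Y$ mirror to $S$ in \cite{KS}. There are no corrections in this case.
\end{example}

\section{Conclusions}\label{conclusions}
The quantum corrections anticipated in \cite{BMP} can be incorporated in a transform with values on the complex manifold $\X$. It applies to branes with arbitrary caustics, and it reproduces Floer cohomology with its product. In particular, the sheaf with Floer cohomology as its fibres, which Fukaya proposed under a convergence assumption, exists without that assumption, in the sense of Theorem \ref{main}.4.

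The result has limits. It needs a compact base and a large multiple of the symplectic form, whereas the uncorrected transform of \cite{BMP} needs neither. It produces holomorphic objects without a preferred connection, and we have not described its image. We do not prove that the instanton series converges when $b_1(S)>0$; the transform may then depend on the sums chosen for $b_1(S)$ scalars, which are unique up to terms smaller than every power of $t$.

Finally, the conditions (B1)--(B3), and the absence of local systems on the branes, come only from the form in which Theorem \ref{abouzaid} is available. Theorem \ref{transfer} holds for every twisting cochain over every compact integral affine manifold. Any extension of Theorem \ref{abouzaid} to local systems, immersed Lagrangians or bounding cochains therefore passes to $\X_t$ by the same proof.

\section*{Appendix A}
We prove Lemma \ref{implicit}. The claim is clear for elements of $\Xi$, so let $\zeta\notin\Xi$. By maximality there are a finite $\eta\subset\Xi$, an integer $N$ and a nonzero convergent scalar family $G(s,y)$ vanishing at $(\sigma,\tau)=(\eta^{[N]},\zeta^{[N]})$.

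The coefficient of some power of $y$ in $G$ is a nonzero convergent family in $s$. Since $\eta$ is free, $G(\sigma,y)$ is a nonzero element of the Tate algebra in $y$. It therefore has a zero of finite order $r$ at $\tau$. The family $\partial_y^{r-1}G$ becomes convergent after one recentring: for small $t$ the series substituted for $y$ has norm at most $\frac12$, and this absorbs the polynomial factors created by differentiation. Replacing $G$ by this family and increasing $N$, we may assume that
$$G(\sigma,\tau)=0,\qquad\partial_yG(\sigma,\tau)\in kT^\nu(1+\m),\qquad k\in\C^*,\ \nu\in\R.$$

Take a positive integer $M>\nu-v(G)$. Write $\sigma=c+T^{2M}\sigma'$ and $\tau=c'+T^M\tau'$, where $\sigma'=\eta^{[N+2M]}$ and $\tau'=\zeta^{[N+M]}$. The family
$$\Phi(s,y)=y-k^{-1}T^{-M-\nu}\,G(c+T^{2M}s,\,c'+T^My)$$
is convergent, and $\Phi(\sigma',\tau')=\tau'$. By Taylor's formula at $(\sigma,\tau)$,
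$$G(c+T^{2M}s,\,c'+T^My)=T^M\partial_yG(\sigma,\tau)\,(y-\tau')$$
up to terms of valuation at least $2M+v(G)$. Since $v(\tau')>0$, it follows that $v(\Phi)>0$.

Hence the families $F_0=0$, $F_{j+1}(s)=\Phi(s,F_j(s))$ have a limit $F$. Choose $t$ with $\|\Phi\|_t\le1$. By induction $\|F_j\|_t\le1$, so $F$ is convergent. Both $F(\sigma')$ and $\tau'$ are fixed by the contraction $\Phi(\sigma',\cdot)$ of $\{v\ge0\}$, so they are equal. Thus
$$\zeta=\zeta_{\le N+M}+T^{N+M}F(\eta^{[N+2M]}),$$
which has the required form.\hfill$\Box$

\section*{Appendix B}
We prove Proposition \ref{shrink}. We work in the additive category of spaces and approximable operators for the first claim, and in that of Banach spaces for the second. Multiplication by an element of $\Oc(P)$, respectively $\Oc_t(P)$, is a morphism of this category.

The following principle is used repeatedly. Suppose that a complex is a finite direct sum of blocks, that its differential is triangular, and that the diagonal blocks are contractible. Then it has a triangular contraction. Indeed, if $h$ is the sum of the given contractions, $R=dh+hd$ is a unipotent chain map, and $hR^{-1}$ is a contraction. Passing to cones, a triangular chain map is a homotopy equivalence if its diagonal blocks are.

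\medskip
\emph{Step 1: Tate acyclicity with bounds} (an explicit homotopy over $K$ is also used in \cite{Ab3}). Let $P$ be a nonempty polytope of the form $P_I$ or $Q_I$. Consider the augmented \v Cech complex $\bigoplus_J\Oc(P\cap Q_J)$, where $J$ may be empty and $Q_\emptyset=B$. We claim that it has a contraction $h$ with $v(h)\ge0$ and $\|h\|_t<\infty$ for all $t\in(0,1)$.

Let $L$ be the augmented cochain complex, over $\C$, of the nerve of the sets $P\cap Q_j$. It has a basis $1_J$ indexed by the $J$ with $P\cap Q_J\ne\emptyset$. The \v Cech complex is the completed sum of the complexes $Kz^\phi\otimes L$, for $\phi\in\Gamma_P$. Its distinguished basis consists of the vectors $T^{-\mu_J}z^\phi1_J$, where $\mu_J=\min_{P\cap Q_J}\phi$.

For $c\in\R$, the $1_J$ with $\mu_J>c$ span a subcomplex $L_c$. The quotient $L/L_c$ is zero if $c<0$. Otherwise it is the augmented cochain complex of the nerve of a finite cover of the convex set $P\cap\{\phi\le c\}$ by compact convex sets, and is acyclic by the nerve theorem. The graded pieces of the filtration are therefore acyclic, and $L$ has a contraction $(h_{J'J})$ preserving every $L_c$.

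In the distinguished basis its entries are $h_{J'J}T^{\mu_{J'}-\mu_J}$, and only nonnegative exponents occur. As $\phi$ varies, only finitely many chains of subcomplexes of $L$ arise, so finitely many complex matrices $(h_{J'J})$ suffice. This proves the claim.

\medskip
\emph{Step 2: localization.} For a polytope $\Delta=Q_J$, let $C^\Delta_\Pc$ be obtained from $C_\Pc(a,a')$ by replacing each $P_I$ with $P_I\cap\Delta$. Consider the natural map from $C_\Pc$ to the total complex of the \v Cech double complex $\bigoplus_{J\ne\emptyset}C_\Pc^{Q_J}$. Divide its cone into blocks according to the degree in $C_\Pc$. The diagonal blocks are finite sums of the complexes of Step 1, so the map is a homotopy equivalence. The same holds for $\Qc$. Ordering now by $|J|$, it suffices to show that $C^\Delta_\Pc\to C^\Delta_\Qc$ is a homotopy equivalence whenever $\Delta\subset Q_k$ for some $k$.

\medskip
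\emph{Step 3: the local case.} Both complexes project, compatibly, onto the component $I=(k)$, which is $\Oc(\Delta)\otimes\Hom(E_k,E'_k)$. The projections are chain maps and split in each degree. So it is enough to contract their kernels. We treat $\Pc$, the case of $\Qc$ being identical.

For each nonempty $I=(i_0<\dots<i_p)$ not containing $k$, form a block from the components $I$ and $I\cup\{k\}$. These have the same coefficient ring, because $\Delta\subset P_k$. The kernel is the sum of these blocks, and its differential is triangular with respect to $|I|$. Up to signs and a unit $\beta$, each diagonal block is a shifted cone of one of the following maps between Hom complexes:
\begin{itemize}
\item the identity, if $i_0<k<i_p$;
\item composition with $a'_{ki_0}$, if $k<i_0$;
\item composition with $a_{i_pk}$, if $k>i_p$.
\end{itemize}
Each is a homotopy equivalence over the coefficient ring. The blocks are thus contractible, and the Proposition follows.\hfill$\Box$

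\medskip
We close by recalling why (T1) and (T2) hold for ordered cochains and in the presence of a gerbe. Let $j_I\colon V_I\to Y$, or $\X_t$, be the inclusions of the affinoid, or Stein, sets of the cover. Let $\Nc_i$ be the twisted line bundle trivializing the gerbe on $V_i$. The complex defined by $a$ is
$$\E=\bigoplus_Ij_{I*}(\Nc_{i_0}\otimes E_{i_0})[-p],\qquad
(du)_I=\sum_{0<l\le p}(-1)^lu_{I\setminus i_l}+(au)_I .$$
The sheaf version $\mathcal C$ of $C(a,a')$ maps to $R\mathcal Hom(\E,\E')$ by multiplication. Over $V_k$, the argument of Step 3 identifies $\E$ with $\Nc_k\otimes E_k$, and $\mathcal C$ with $\Oc\otimes\Hom(E_k,E'_k)$. So this map is a quasi-isomorphism, as are the restrictions to a shrinking. The terms of $\mathcal C$ are acyclic by the theorems of Tate and Cartan, whence (T1).

For (T2), represent the given object by a bounded below complex of injectives $\mathcal I$, with quasi-isomorphisms $\epsilon_i\colon\Nc_i\otimes E_i\to\mathcal I|_{V_i}$. One extends $(a_i,\epsilon_i)$ to a twisting cochain and a closed morphism to $\mathcal I$ by induction on $|I|$. At each step, $(a_I,\epsilon_I)$ has to be a primitive of a cocycle in $\Hom_{V_I}(\Nc_{i_p}\otimes E_{i_p},\operatorname{Cone}\epsilon_{i_0})$, and this complex is acyclic because $V_I$ is affinoid.

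\end{document}
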